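\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The open ASEP in the maximal current phase]{Scaling limit and mixing time of the open ASEP in the maximal current phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the asymmetric simple exclusion process on $\{1,\dots,N\}$, at fixed asymmetry, in contact with arbitrary reservoirs in the maximal current phase. On the time scale $N^{3/2}$ and from any continuous initial profile, we prove that the height fluctuations converge to the KPZ fixed point obtained by confining the paths of the directed landscape to a strip. The limit depends on none of the microscopic rates. We also prove that the mixing time is of order $N^{3/2}$, as conjectured by Gantert, Nestoridi and Schmid, and that there is no cutoff.
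\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
A driven particle system placed between two reservoirs settles into a steady state which carries a current. The basic example is the \emph{open asymmetric simple exclusion process} (open ASEP). When both reservoirs are strong enough, the system selects the largest current that its bulk can sustain. This is the \emph{maximal current phase}, where the fluctuations are expected to be of Kardar--Parisi--Zhang (KPZ) type on the scale of the whole system.

For \emph{weak} asymmetry this is well understood. Gon\c calves, Perkowski and Simon \cite{GPS} derived the stochastic Burgers equation with Dirichlet boundary conditions from the stationary process with asymmetry $N^{-1/2}$ and reservoirs at density $\frac12$. Corwin and Shen \cite{CS}, Parekh \cite{Par} and Yang \cite{Yang} obtained the open KPZ equation for wider classes of reservoirs and initial data. In all these works the asymmetry vanishes, and the reservoirs are tuned to within $N^{-1/2}$ of the corner of the maximal current phase, called the \emph{triple point}.

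Much less is known about the dynamics when the rates are fixed. On the line, the ASEP converges to the KPZ fixed point \cite{MQR,QS,ACH2} and to the directed landscape \cite{DOV,ACH1}. Limits on a ring were obtained recently in \cite{BLL,ACS}, and on a half-line, for totally asymmetric models, in \cite{Zha,DZ}. As pointed out in \cite{ACS}, no such limit was available for the ASEP on an interval, where only the steady state had been analyzed \cite{DEL,USW,BW}.

A related question is how fast the steady state is reached. The Bethe ansatz predicts a relaxation time of order $N^{3/2}$ \cite{dGE}, and Gantert, Nestoridi and Schmid \cite{GNS} conjectured the same order for the mixing time. For totally asymmetric jumps this was proved by Schmid \cite{Sch} up to a logarithm, which Schmid and Sly \cite{SS} removed. Both proofs use last passage percolation, which does not describe the dynamics once particles can jump backwards. With backward jumps, Ferrari and Schmid \cite{FS} treated the triple point. To our knowledge the conjecture has remained open inside the maximal current phase.

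\subsection{Purposes of this work}
We answer both questions, for every fixed asymmetry and all reservoirs in the maximal current phase.
\begin{itemize}
\item (Theorem \ref{theo:conv}) The height fluctuations converge to a KPZ fixed point on $[0,1]$, given by a variational formula over the paths of the directed landscape that stay in the strip.
\item (Theorem \ref{theo:mix}) The mixing time is of order $N^{3/2}$, and there is no cutoff.
\end{itemize}
The first result is the counterpart of the convergence theorem of \cite{GPS} without weak asymmetry, without tuning of the reservoirs and without stationarity. It extends to reservoirs with non-local or history-dependent rates (Corollary \ref{cor:univ}).

\subsubsection{Reservoirs as hard walls}
In the maximal current phase the stationary current equals $\frac14+\frac3{8N}+o(\frac1N)$, whatever the reservoirs. Over a time $N^{3/2}$, a change of reservoir therefore changes the transported mass by $o(\sqrt N)$, and a displacement of the boundary by $\theta N$ changes it by $O(\theta\sqrt N)$. This first moment computation replaces any analysis of the boundary layer, and no half-space formula is needed.

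\subsubsection{The confinement principle}
It remains to compare the open process with the process on $\bb Z$. Theorem \ref{theo:conf} states that, for a short macroscopic time and away from the boundary, they coincide exactly with high probability. Its proof compares particles of different classes with a blocking measure, an idea that we take from Bal\'azs and Sepp\"al\"ainen \cite{BS} and from \cite{GNS}. Building a limit in finite volume from short pieces of the full-space dynamics is also the strategy of \cite{ACS} on the ring.

\subsubsection{Exact coalescence}
A scaling limit does not see $o(\sqrt N)$ discrepancies between two copies of the process, whereas mixing requires all of them to disappear. We first open a macroscopic gap in the set of discrepancies. For this we place both copies between two stationary processes, as is done in last passage percolation \cite{BBS}, and we use Martin's description \cite{Mar} of the joint law of the latter. We then show that, with positive probability, a large fluctuation inside the gap expels every discrepancy through the reservoirs. A large fluctuation is also what forces coalescence in \cite{SS}.

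\subsection{Outline of the paper}
Section \ref{s2} defines the dynamics and recalls its invariant measures. Section \ref{s3} defines the limit and states the results. In Section \ref{s4} we prove the convergence, assuming the confinement principle, which is proved in Section \ref{s5}. Section \ref{s6} is devoted to mixing. The appendix derives the estimates on invariant measures from the literature.

\section{Model and definitions}\label{s2}

\subsection{The microscopic dynamics}
Fix $p>q>0$. By a change of time we assume $p-q=1$, and we write $r=q/p$. Each bond $\{x,x+1\}$ of $\bb Z$ carries two independent Poisson clocks, of rates $p$ and $q$. When the first one rings, a particle at $x$ jumps to $x+1$ if that site is empty. The second one does the same from $x+1$ to $x$. This defines the ASEP on $\bb Z$.

The \emph{open ASEP} $\eta_t\in\{0,1\}^{\Lambda_N}$, where $\Lambda_N=\{1,\dots,N\}$, uses the clocks of the bonds inside $\Lambda_N$ and four more clocks. These fill site $1$ at rate $\alpha$, empty it at rate $\gamma$, empty site $N$ at rate $\beta$ and fill it at rate $\delta$. The rates are non-negative and fixed. Throughout the paper we assume that they lie in the \emph{maximal current phase}, namely
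\begin{equation}\label{eq:MC}
\alpha-\gamma>\tfrac12,\qquad \beta-\delta>\tfrac12 .
\end{equation}
The reservoirs of density $\frac12$ in \cite{GPS} correspond to two equalities in \eqref{eq:MC}.

\medskip
\textbf{Notations:} All processes are driven by the same clocks, and initial data are independent of the clocks. The constant $C$ may depend on the rates and may change from line to line. We omit integer parts when they play no role. By \emph{symmetry} we mean the reflection of space combined with the exchange of particles and holes. It preserves the bulk dynamics and \eqref{eq:MC}.

\subsection{Height function and confined processes}
A \emph{height function} of $\eta$ satisfies
\[
h(t,x)-h(t,x-1)=1-2\eta_t(x),\qquad h(t,x)-h(0,x)=2J_t(x)-\tfrac t2,
\]
where $J_t(x)$ is the net number of particles that have crossed $\{x,x+1\}$ from left to right. For the open process $x\in\{0,\dots,N\}$, and $J_t(0)$, $J_t(N)$ are the currents through the reservoirs. Its \emph{height fluctuation field} is
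\[
\hh^N(t,u)=-(N/2)^{-1/2}\,h(tT_N,uN),\qquad T_N=2(N/2)^{3/2},
\]
linearly interpolated in $u\in[0,1]$. We use the same scaling on other domains.

Let $a(t)<b(t)$ be deterministic integer paths with unit steps. We denote by $\eta^{[a}$ the process $\eta$ modified by keeping the sites $x\le a(t)$ occupied at all times, by $\eta^{b]}$ the one in which the sites $x>b(t)$ are kept empty, and by $\eta^{[a,b]}$ the \emph{confined process}, in which both are done. Their heights agree initially with $h$ on $[a,b]$. If $\eta$ is open we require $1\le a<b\le N-1$. The confined process depends only on the initial data and on the clocks in $[a,b]$. For constant $a,b$ it is an open ASEP with $\alpha=\beta=p$ and $\gamma=\delta=0$, which satisfies \eqref{eq:MC}.

The following properties are checked one clock ring at a time.
\begin{enumerate}
\item[(M1)] For two copies of the same dynamics, the order $\eta\le\eta'$ is preserved, and $\sup_x(h-h')$ is non-increasing in time.
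\item[(M2)] If $h'$ is confined to $[a,b]$, and $h$ is any process that follows the bulk dynamics on these bonds, then $\max_{a(t)\le x\le b(t)}(h-h')(t,x)$ is non-increasing.
\item[(M3)] We have $\eta^{b]}\le\eta\le\eta^{[a}$ and $\eta^{b]}\le\eta^{[a,b]}\le\eta^{[a}$. Hence $\eta^{[a,b]}=\eta$ at all sites where $\eta^{b]}=\eta=\eta^{[a}$. If this holds on a window of several sites during $[0,T]$, the heights also agree there.
\end{enumerate}

\subsection{Invariant measures}
Let $\mu_N$ be the invariant measure of the open ASEP and $\mc J_N$ its mean current. The next proposition follows from \cite{USW,BW}.

\begin{proposition}\label{prop:stat}
Under \eqref{eq:MC} we have $\mc J_N=\frac14+\frac3{8N}+o(\frac1N)$. Under $\mu_N$, the profile $\hh^N(0,\cdot)-\hh^N(0,0)$ converges in law in $C([0,1])$ to $B+B^{\rm ex}$, the sum of a standard Brownian motion and an independent standard Brownian excursion.
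\end{proposition}

On $\bb Z$, let $\xi^m$ be the stationary process started from the Bernoulli product measure of density $\frac{1-m}2$. Its height $h^m$ is normalized by $h^m(0,0)=0$, unless stated otherwise. The following bound is a consequence of the tail estimates of \cite{LS}.

\begin{proposition}\label{prop:max}
For all $|m|\le\frac12$ and $\ell\ge1$,
\[
\bb E\Big[\sup_{t\le\ell^{3/2}}\ \sup_{|x-mt|\le10\ell}\big|h^m(t,x)-mx+\tfrac12m^2t\big|^4\Big]\le C\ell^2 .
\]
\end{proposition}

Both propositions are proved in Appendix \ref{app}.

\section{The confined KPZ fixed point and statement of the results}\label{s3}

\subsection{The directed landscape}
We use the following facts from \cite{DOV}. The directed landscape $\mc L(v,s;u,t)$, $s<t$, is a continuous random function with independent increments in time. It satisfies
\[
\mc L(v,s;u,t)\ge\mc L(v,s;w,s')+\mc L(w,s';u,t),\qquad s<s'<t .
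\]
The \emph{length} $|\zeta|$ of a continuous path is the infimum, over partitions, of $\sum_i\mc L(\zeta(t_{i-1}),t_{i-1};\zeta(t_i),t_i)$. Between any two points there is a \emph{geodesic}, of length $\mc L$. The variable $t^{-1/3}\mc L(u,0;u,t)$ has the GUE Tracy--Widom law, so it exceeds $z\ge1$ with probability at least $e^{-Cz^{3/2}}$. On any bounded region of space-time,
\begin{equation}\label{eq:mod}
\Big|\mc L(v,s;u,t)+\frac{(u-v)^2}{t-s}\Big|\le\cc\,(t-s)^{1/4},\qquad \bb P(\cc>z)\le Ce^{-z^{3/2}/C},
\end{equation}
and the bound grows at most as a power of the logarithm of the size of the region. Cutting a path in three pieces, we see that if $\zeta$ is defined on $[0,t]$ and visits two points of the region at distance $\theta$, then
\begin{equation}\label{eq:wander}
|\zeta|\le3\cc\, t^{1/4}-\theta^2/t .
\end{equation}

We rely on the convergence of the ASEP on $\bb Z$ due to Aggarwal, Corwin and Hegde \cite{ACH1,ACH2}.
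\begin{enumerate}
\item[(ACH)] Take finitely many rescaled initial profiles on $\bb Z$, which converge locally uniformly to continuous functions $f_i$ and are bounded above by $C(1+|u|)$. Then at finitely many positive times their evolutions converge jointly in law, locally uniformly in $u$, to $\sup_v\{f_i(v)+\mc L(v,0;u,t)\}$.
\end{enumerate}

\subsection{The confined KPZ fixed point}
\begin{definition}
For a compact interval $I$ and $f\in C(I)$, the \emph{KPZ fixed point confined to $I$} is
\[
\hh_I^f(t,u)=\sup\big\{f(\zeta(0))+|\zeta|\ ;\ \zeta\in C([0,t],I),\ \zeta(t)=u\big\},\qquad t>0,\ u\in I.
\]
We omit the index when $I=[0,1]$.
\end{definition}

\subsection{Statement of the theorems}

\begin{theorem}[Convergence of the height field]\label{theo:conv}
Assume \eqref{eq:MC}, and suppose that $\hh^N(0,\cdot)$ converges uniformly to $f\in C([0,1])$. Then for every $t>0$ the function $\hh^f(t,\cdot)$ is almost surely finite and continuous, and
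\[
\hh^N(t,\cdot)\longrightarrow\hh^f(t,\cdot)\qquad\text{in law in }C([0,1]).
\]
The convergence holds jointly for finitely many times and initial profiles, with the same landscape $\mc L$.
\end{theorem}

At $u=0$ this gives the limiting fluctuations of the current through the reservoir. For the second theorem, let
\[
d_N(t)=\max_{\eta}\big\|\bb P_\eta(\eta_t\in\cdot)-\mu_N\big\|_{\rm TV},\qquad t^N_{\rm mix}(\eps)=\inf\{t\,;\,d_N(t)\le\eps\}.
\]

\begin{theorem}[Mixing time]\label{theo:mix}
Assume \eqref{eq:MC}. Then:
\begin{enumerate}
\item $\lim_{t\to0}\liminf_{N\to\infty}d_N(tT_N)=1$;
\item $\limsup_{N\to\infty}d_N(tT_N)<1$ for every $t>0$;
\item $d_N(tT_N)\le Ce^{-t/C}$ for all $N$ and $t$.
\end{enumerate}
In particular $t^N_{\rm mix}(\eps)$ is of order $N^{3/2}$ for each $\eps\in(0,1)$, and there is no cutoff.
\end{theorem}

\begin{corollary}[General reservoirs]\label{cor:univ}
Theorem \ref{theo:conv} remains true if the four reservoir rates are replaced by bounded predictable processes such that $\alpha_t\ge\alpha$, $\beta_t\ge\beta$, $\gamma_t\le\gamma$ and $\delta_t\le\delta$.
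\end{corollary}

\begin{corollary}[Ergodicity of the limit]\label{cor:erg}
The law of $B+B^{\rm ex}$ is invariant for $\hh(t,\cdot)-\hh(t,0)$. For every $f$, the law of $\hh^f(t,\cdot)-\hh^f(t,0)$ is within $Ce^{-t/C}$ of it in total variation.
\end{corollary}

\begin{remark}
Item (3) of Theorem \ref{theo:mix} implies that the spectral gap is at least $N^{-3/2}/C$. We do not prove a matching upper bound on the gap. We also do not treat the case of an equality in \eqref{eq:MC}, where the limit should be different.
\end{remark}

\section{Proof of Theorem \ref{theo:conv}}\label{s4}

We place the open process between two evolutions built from the ASEP on $\bb Z$. We do this first for stationary initial data, and then remove that assumption. Fix $t>0$ and write $I=[0,1]$.

\subsection{The confinement principle}
\begin{theorem}[Confinement principle]\label{theo:conf}
Fix $\theta\in(0,1)$. Let $d=\theta N$ and $0\le c<c'\le N$, with $c'-c\ge d$. For $\tau\in(0,1)$ set
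\begin{equation}\label{eq:kappa}
T=\tau T_N,\qquad\kappa=\tau^{-1/2}\sqrt N .
\end{equation}
Let $h$ be an ASEP on $\bb Z$, coupled in any way at time zero with $h^0$. Let $\mc G$ be the event that
\[
h(0,\cdot)\le\kappa\ \text{ on }[c-3d,c'+3d],\qquad h(0,\cdot)\ge h^0(0,\cdot)-\kappa\ \text{ on }\bb Z .
\]
Then
\[
\limsup_{N\to\infty}\bb P\Big(\mc G,\ h^{[c-2d,c'+2d]}\ne h\text{ somewhere on }[0,T]\times[c,c']\Big)\le C(\theta)\tau^2 .
\]
\end{theorem}

The proof is postponed to Section \ref{s5}.

\subsection{Changing and moving the reservoirs}
\begin{lemma}\label{lem:walls}
Let $\theta\in(0,1)$. Consider the open ASEP $\hh^N$, the process $\hh^{\rm in}$ confined to $[1,N-1]$, and the process $\hh^{\rm out}$ confined to $[-\theta N,(1+\theta)N]$. Their initial data can be coupled so that each has stationary increments and, for every $\eps>0$ and $s\in\{0,t\}$,
\[
\lim_{\theta\to0}\limsup_{N\to\infty}\bb P\big(\|\hh^{\rm in}(s)-\hh^N(s)\|+\|\hh^{\rm out}(s)-\hh^N(s)\|>\eps\big)=0 .
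\]
Here $\|\cdot\|$ is the supremum norm on the common domain.
\end{lemma}

\begin{proof}
We change one boundary at a time. Let $\eta,\eta'$ be two open processes in the maximal current phase with the same right end $b$ and the same right reservoir. Assume that $\eta'$ is obtained by keeping occupied the sites $x\le a$, where $a$ is at distance at most $\theta N+1$ from the left end of $\eta$. The order $\eta\le\eta'$ on $(a,b]$ is preserved, so the pair has an invariant law supported on ordered configurations. Start from this law, with $h(0,b)=h'(0,b)$.

Let $D_s$ be the number of discrepancies in $(a,b]$ at time $s$, and $X_s$ the number that have left through the right reservoir. Then
\[
0\le h'(s,x)-h(s,x)\le2X_s+2D_s,\qquad a\le x\le b .
\]
The mean of $X_s$ is $s$ times the difference of the stationary currents. By Proposition \ref{prop:stat},
\[
\bb E[X_{tT_N}]\le Ct(\theta+o(1))\sqrt N .
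\]
Moreover $2D_s\ge0$ is the difference between the increments of $h$ and $h'$ over $[a,b]$. By Proposition \ref{prop:stat}, these two increments divided by $\sqrt N$ have the same limiting law as $N\to\infty$ and then $\theta\to0$. Since they are ordered, $D_s/\sqrt N$ tends to zero in probability.

The same holds at the right boundary by symmetry. Two such comparisons lead from $\hh^N$ to $\hh^{\rm in}$, and two more from $\hh^{\rm in}$ to $\hh^{\rm out}$. It remains to glue the four initial couplings along their common marginals.
\end{proof}

\subsection{An approximation built on the whole line}
Let $\tau=2^{-j}t$ and $P\ge2$. For $g\in C(I)$ define
\[
g^P(v)=g(\bar v)-P\,|v-\bar v|,\qquad v\in\bb R,
\]
where $\bar v$ is the point of $I$ closest to $v$. A lattice profile on $[0,N]$ is extended in the same way, using a fixed lattice approximation of the slope $P$. Consider the following operation: extend the profile, run the ASEP on $\bb Z$ for a time $\tau T_N$, and restrict to $[0,N]$. Let $U^N_{\tau,P}(g)$ be the rescaled result of $2^j$ consecutive such operations, started from $g$. By (M1), the map $U^N_{\tau,P}$ is monotone, commutes with constants and is a contraction for $\|\cdot\|$.

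Suppose that $f_N\to f$. By (ACH) and the independence of the clocks in disjoint time intervals, $U^N_{\tau,P}(f_N)$ converges in law in $C(I)$ to the corresponding iteration $U_{\tau,P}(f)$ for the directed landscape. The convergence is joint for finitely many choices of $f,t,\tau,P$. As $P\to\infty$, the continuity and the parabolic decay of $\mc L$ show that $U_{\tau,P}(f)$ converges uniformly to
\[
U_\tau(f)(u)=\max\Big\{f(u_0)+\sum_{i=1}^{2^j}\mc L\big(u_{i-1},(i-1)\tau;u_i,i\tau\big)\ ;\ u_i\in I,\ u_{2^j}=u\Big\}.
\]

\begin{lemma}\label{lem:paths}
$U_\tau(f)(u)$ decreases to $\hh^f(t,u)$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Refining the partition decreases the sum, and $U_\tau(f)\ge\hh^f(t,\cdot)$ by definition of the length. Suppose that the limit $\ell$ is finite, since otherwise there is nothing to prove. Along a subsequence, the maximizers converge at all dyadic multiples of $t$ to a function $\zeta$. For every dyadic partition, the sum associated with $\zeta$ is at least $\ell-f(\zeta(0))$. By \eqref{eq:mod}, $|\zeta(s)-\zeta(s')|^2/|s-s'|$ is then bounded. Thus $\zeta$ extends to a continuous path in $I$, and $f(\zeta(0))+|\zeta|\ge\ell$ by continuity of $\mc L$.
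\end{proof}

\subsection{Stationary initial data}
We claim that if $\hh^N$ starts from $\mu_N$, then for every $\eps>0$
\begin{equation}\label{eq:claim}
\lim_{\tau\to0}\limsup_{P\to\infty}\limsup_{N\to\infty}\bb P\big(\|U^N_{\tau,P}(\hh^N(0))-\hh^N(t)\|>\eps\big)=0 .
\end{equation}
We use the coupling of Lemma \ref{lem:walls}. Applying (M2) at each of the $2^j$ steps gives
\begin{equation}\label{eq:upper}
\hh^{\rm in}(t)\le U^N_{\tau,P}(\hh^N(0))+\|\hh^{\rm in}(0)-\hh^N(0)\| .
\end{equation}

For the opposite bound, fix $\theta$ and $i<2^j$. Extend the profile $\hh^{\rm out}(i\tau)$ to $\bb R$ by letting it decrease with unit slope away from $[-\theta,1+\theta]$, and call the result $g_i$. We apply Theorem \ref{theo:conf} to the ASEP on $\bb Z$ started from $g_i-g_i(0)$, with $c=0$, $c'=N$, $d=\theta N/4$ and an independent $h^0(0,\cdot)$. The supremum of $|B+B^{\rm ex}|$ has Gaussian tails, and the supremum of a Brownian motion with negative drift has exponential tails. By stationarity and Proposition \ref{prop:stat}, we thus have $\limsup_N\bb P(\mc G^c)\le C(\theta)\tau^2$.

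By (M2), the height $h^{\rm out}$ is below that of the process confined to $[-2d,N+2d]$. So, outside an event of asymptotic probability $C(\theta)\tau^2$, the function $\hh^{\rm out}((i+1)\tau)$ is, on $I$, above the evolution of $g_i$ on the whole line.

Next, $g_i\ge(g_i|_I)^P-\omega_i$ on $\bb R$, where $\omega_i$ tends to zero in probability as $N\to\infty$ and then $P\to\infty$. This follows from the tightness in Proposition \ref{prop:stat}. By (M1) and induction on $i$,
\begin{equation}\label{eq:lower}
\hh^{\rm out}(t)\ge U^N_{\tau,P}(\hh^N(0))-\|\hh^{\rm out}(0)-\hh^N(0)\|-\sum_{i<2^j}\omega_i\qquad\text{on }I,
\end{equation}
outside an event of asymptotic probability $C(\theta)t\tau$. We combine \eqref{eq:upper} and \eqref{eq:lower} with Lemma \ref{lem:walls}, and let $N\to\infty$, $P\to\infty$, $\tau\to0$ and $\theta\to0$, in this order. This proves \eqref{eq:claim}.

\subsection{General initial data}
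Let now $\hh^N$ start from $f_N\to f$. We may assume $f(0)=0$. Let $g_N$ be an independent stationary profile with $g_N(0)=0$. The law of $B+B^{\rm ex}$ has full support among continuous functions vanishing at $0$, so
\[
\liminf_{N\to\infty}\bb P(\|g_N-f_N\|<\eps)>0 .
\]
This event is independent of the clocks, and both evolutions are contractions. Therefore
\[
\bb P\big(\|U^N_{\tau,P}(f_N)-\hh^N(t)\|>3\eps\big)\;\bb P\big(\|g_N-f_N\|<\eps\big)
\]
is at most the probability in \eqref{eq:claim}. Hence \eqref{eq:claim} also holds for the initial data $f_N$.

It follows that $U_\tau(f)$ is a Cauchy sequence in probability in $C(I)$. Being monotone, it converges uniformly almost surely, and its limit is $\hh^f(t,\cdot)$ by Lemma \ref{lem:paths}. Thus $\hh^f(t,\cdot)$ is continuous and $\hh^N(t,\cdot)$ converges to it in law. The convergence is joint because that of the approximations is. This proves Theorem \ref{theo:conv}. \qed

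\begin{remark}\label{rem:indep}
The same proof shows that the processes confined to finitely many intervals $NI_k$ converge to the $\hh_{I_k}$, jointly with the open process. Processes confined to disjoint intervals use disjoint sets of clocks, so the corresponding $\hh_{I_k}$ are independent.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:univ}]
Realize the new rates by adding rings to the clocks $\alpha,\beta$ and deleting rings from the clocks $\gamma,\delta$. The resulting height is above the one with constant rates. By (M2) it is below the one confined to $[1,N-1]$. These two converge jointly to the same limit.
\end{proof}

\section{Proof of the confinement principle}\label{s5}

\subsection{Particles of lower class stay behind}
Let $\eta^1\le\eta^2\le\eta^3$ be three coupled processes. A site with $\eta^1=0$ and $\eta^3=1$ holds a \emph{second class} particle if $\eta^2=1$, and a \emph{third class} particle otherwise. Set
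\[
g=\tfrac12(h^2-h^1),\qquad k=\tfrac12(h^3-h^1).
\]
The additive constants are chosen so that $g$ is integer valued and, at time zero, $h^3=h^2$ to the right of all third class particles. Then $g$ is non-increasing in $x$. The difference $k(t,x)-g(t,x)$ counts the third class particles which are to the right of $x$ or have left through the right reservoir.

\begin{lemma}\label{lem:priority}
Let $R\in\bb Z$, $M\ge1$ and $T>0$. Each of the following holds outside an event of probability $C(1+T)r^M$.
\begin{enumerate}[(a)]
\item Let $\eta^1,\eta^2$ be both open or both on $\bb Z$, and let $\eta^3=(\eta^2)^{[a}$. Suppose that $g(t,a(t))\ge R$ for all $t\le T$. Then $\eta^3_t=\eta^2_t$ to the right of $x$, whenever $t\le T$, $x\ge a(t)$ and $g(t,x)<R-M$.
\item Let all three processes be open. Assume that initially there are $R$ second class particles, all to the right of the third class particles, and that $g(0,N)=0$. If $k(T,N)\ge R+M$, then $\eta^1_T=\eta^2_T$.
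\end{enumerate}
\end{lemma}

\begin{proof}
We give the index $k(t,x-1)$ to the particle of second or third class at site $x$. In case (a) we only consider sites $x>a(t)$. Indices increase from right to left. They are carried along by the motion of the set $\{\eta^1\ne\eta^3\}$, which is determined by $(\eta^1,\eta^3)$. A particle that leaves through a reservoir keeps its index and its class, except that in case (a) we forget those which leave on the left. In the open case we complete the list by frozen second class particles on the right, and in case (b) also by frozen third class particles on the left.

Let $G_t(i)$ be the function whose increment $G_t(i)-G_t(i-1)$ is $1$ if particle $i$ is of second class and $0$ otherwise, normalized by $G_t(k(t,x))=g(t,x)$. In case (a) it is defined for $i\le k(t,a(t))$, and $G_0(i)=i$. In case (b), $G_0(i)=\min(i,R)$.

Call $i$ \emph{active} if the particles $i$ and $i+1$ occupy neighbouring sites. The two clocks of the bond between them then have no effect on $(\eta^1,\eta^3)$. The clock of rate $p$ raises $G(i)$ by one if this is possible, and the clock of rate $q$ lowers it by one if this is possible. Apart from the last index in case (a), $G$ changes in no other way.

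Consider the functions $\mathsf B:\bb Z\to\bb Z$ with increments in $\{0,1\}$ that equal $\min(i,R)$ for large $|i|$. Give them the weights
\[
r^{\sum_i(\min(i,R)-\mathsf B(i))}.
\]
These functions are in bijection with integer partitions, and the weights are summable. The normalized weights form the \emph{blocking measure}, which is reversible for the move at each single index. Start $\mathsf B_t$ from this measure, independently of everything else, and update it with the clocks of the active indices. Conditionally on the trajectory of $(\eta^1,\eta^3)$, the law of $\mathsf B_t$ is the blocking measure at all times.

A partition has a part of size at least $M$ with probability at most $Cr^M$, and the same holds for its transpose. So the event
\begin{equation}\label{eq:block}
\mathsf B_t(R-M)=R-M,\qquad \mathsf B_t(R+M)=R
\end{equation}
fails at time zero with probability at most $Cr^M$. It can only be destroyed by a move at one of these two indices, and the mean rate of such moves is at most $Cr^M$. Hence \eqref{eq:block} holds for all $t\le T$ outside an event of probability $C(1+T)r^M$.

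We have $\mathsf B_0\le G_0$, and the common moves preserve this order. In case (a), the value of $G_t$ at its last index is $g(t,a(t))\ge R\ge\max\mathsf B_t$. Thus $\mathsf B_t\le G_t$ for all $t\le T$ in both cases, and in particular
\[
g(t,x)\ge\mathsf B_t(k(t,x)).
\]
If $g(t,x)<R-M$, then \eqref{eq:block} forces $k(t,x)<R-M$, and so $g(t,x)\ge k(t,x)$. This gives (a). If $k(T,N)\ge R+M$, then $g(T,N)\ge R$, which means that all second class particles have left. This gives (b).
\end{proof}

\subsection{Comparison with a stationary process}
\begin{lemma}\label{lem:tube}
Let $|m|\le\frac14$, $1\le\lambda\le\frac14\sqrt\ell$ and $T\le\ell^{3/2}/\lambda$. Let $h$ be any process that follows the bulk dynamics in the tube $|x-mt|\le4\ell$. With probability at least $1-C\lambda^{-2}$,
\[
h(t,x)\le h^m(t,x)+\max_{|y|\le4\ell}(h-h^m)(0,y)\qquad\text{for all }t\le T,\ |x-mt|\le\ell .
\]
\end{lemma}

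\begin{proof}
Let $a(t)=mt-4\ell$ and $b(t)=mt+4\ell$. By (M2), it suffices to show that $h^m$ coincides with its version confined to $[a,b]$ for $|x-mt|\le\ell$. By (M3) and symmetry, it suffices to show that $(\xi^m)^{[a}=\xi^m$ to the right of $mt-\ell$.

Put $\sigma=\lambda/\sqrt\ell$, so that $\sigma T\le\ell$. We apply Lemma \ref{lem:priority}(a) to $\eta^1=\xi^{m+\sigma}\le\eta^2=\xi^m$. By Proposition \ref{prop:max}, with probability at least $1-C\lambda^{-2}$,
\[
\big|2g(t,x)+\sigma(x-mt)-\tfrac12\sigma^2t\big|\le\tfrac12\sigma\ell\qquad\text{throughout the tube.}
\]
On this event $g(t,a(t))\ge\frac74\sigma\ell$ and $g(t,mt-\ell)\le\sigma\ell$. We take $R=\frac74\sigma\ell$ and $M=\frac12\sigma\ell$. Since $M\ge\frac12\sqrt\ell$, the error $(1+T)r^M$ is at most $C/\ell\le C\lambda^{-2}$.
\end{proof}

Let $d=\theta N$, and let $T,\kappa$ be as in \eqref{eq:kappa}, with $\tau$ small. Take $m=0$, $\ell=d/4$ and $\lambda=\ell^{3/2}/T$ in Lemma \ref{lem:tube}, and use Proposition \ref{prop:max}. For $N$ large, and for any process that follows the bulk dynamics on $[y-d,y+d]$, we obtain
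\begin{equation}\label{eq:U}
\bb P\Big(h(0,\cdot)\le\kappa\text{ on }[y-d,y+d],\ \ \sup_{t\le T}h(t,y)>2\kappa\Big)\le C(\theta)\tau^2 .
\end{equation}

\subsection{End of the proof of Theorem \ref{theo:conf}}\label{ssec:end}
We may assume that $\tau$ is small. Put $a=c-2d$ and $b=c-d$. By (M3) and symmetry, it suffices to show that $\eta^{[a}=\eta$ to the right of $c$ during $[0,T]$.

Let $\eta^\circ\le\eta$ be the process obtained by removing at time zero all particles to the right of $b$, with $h^\circ(0,\cdot)=h(0,\cdot)$ to the left of $b$. We claim that on $\mc G$, outside an event of probability $C(\theta)\tau^2$, we have for all $t\le T$
\begin{equation}\label{eq:four}
\begin{aligned}
h^\circ(t,a)&\le2\kappa,&\qquad h(t,a)&\ge-2\kappa,\\
h(t,c)&\le2\kappa,& h^\circ(t,c)&\ge\frac{d^2}{2T}-3\kappa .
\end{aligned}
\end{equation}
The two upper bounds follow from \eqref{eq:U}. The bound on $h(t,a)$ follows from $h\ge h^0-\kappa$, which is preserved by (M1), and from Proposition \ref{prop:max}.

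For the last bound let $m=d/T$. Couple $\xi^m\le\xi^0$ and normalize $h^m(0,b)=h^0(0,b)$. To the left of $b$ we have $h^m(0,\cdot)\le h^0(0,\cdot)$, and to the right of $b$ the function $h^\circ(0,\cdot)$ has the largest possible slope. Hence $h^\circ\ge h^m-\kappa$ at time zero, and therefore at all times. The mean of $h^m(t,c)$ is $md-\frac12m^2t\ge d^2/(2T)$, so Proposition \ref{prop:max} gives the claim.

Now $d^2/T$ is of order $\theta^2\tau^{-1}\sqrt N$, which is much larger than $\kappa$ for small $\tau$. We apply Lemma \ref{lem:priority}(a) with $\eta^1=\eta^\circ$, $\eta^2=\eta$, $R=-2\kappa$ and $M=\kappa$. By \eqref{eq:four}, $g(t,a)\ge R$ and $g(t,c)<R-M$ for all $t\le T$. This ends the proof. \qed

\section{Mixing}\label{s6}

In this section we prove Theorem \ref{theo:mix}. Processes are open unless stated otherwise.

\subsection{Uniform bounds on the height}
We first show that after a time of order $N^{3/2}$ the whole profile is close to its initial minimum, however steep it was at the start.

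\begin{proposition}\label{prop:spread}
Let $\eps>0$ and $0<t_0<t_1$. There exists $K$ such that for $N$ large, for any initial condition and any $T\in[t_0T_N,t_1T_N]$, each of the events
\begin{align}
\max_xh(T,x)&\le\min_xh(0,x)+K\sqrt N,\label{eq:E2}\\
\min_{t\le T}\min_xh(t,x)&\ge\min_xh(0,x)-K\sqrt N\label{eq:E1}
\end{align}
has probability at least $1-\eps$.
\end{proposition}

\begin{proof}
Assume that $\min_xh(0,x)=h(0,y)=0$. We prove \eqref{eq:E2} by carrying an upper bound along a chain of windows. Let $\ell_j=2^{-j}N/3$ for $0\le j\le j_*$, where $\ell_{j_*}$ is of order $\sqrt N$. A \emph{$j$-window} is an interval of length $\ell_j$ at distance at least $\ell_j$ from $0$ and $N$. For a large constant $\lambda$ set
\[
\lambda_j=2^{j/4}\lambda,\qquad s_j=\frac{(\ell_j/10)^{3/2}}{2\lambda_j},\qquad S_j=\sum_{i=j}^{j_*}s_i\in[s_j,2s_j].
\]

Let $W$ be a $j$-window and $W'$ a $j'$-window, with $|j-j'|\le1$ and at distance at most $10\ell_j$ from $W$. Let $s\in[s_j,2s_j]$. Then, from any configuration,
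\begin{equation}\label{eq:step}
\bb P\Big(\max_{W'}h(s,\cdot)>\max_Wh(0,\cdot)+C\lambda_j\sqrt{\ell_j}\Big)\le C\lambda_j^{-2}.
\end{equation}
Indeed, cover $W'$ by a bounded number of intervals of radius $\ell=\ell_j/10$. Join the center of $W$ to the center of each of them by a tube as in Lemma \ref{lem:tube}. These tubes stay in the bulk. Their slopes satisfy $|m|\le C\lambda_j/\sqrt\ell$, which tends to zero because $\lambda_j\le C\lambda N^{1/8}$. By Lemma \ref{lem:tube} and Proposition \ref{prop:max}, with probability at least $1-C\lambda_j^{-2}$ the height increases by at most
\[
\tfrac12m^2s+5|m|\ell+\lambda_j\sqrt\ell\le C\lambda_j\sqrt{\ell_j}.
\]

Let $W_j$ be a $j$-window closest to $y$. Initially $h\le C\sqrt N$ on $W_{j_*}$. We use \eqref{eq:step} to pass from $W_{j_*}$ to $W_{j_*-1}$, and so on up to $W_0=[N/3,2N/3]$. This takes a time at most $S_0$, and $4S_0<T$ if $\lambda$ is large. With at most $C(t_1)\lambda$ further steps from $W_0$ to itself, we reach the time $T-S_0$.

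Next let $V_j=[\ell_j,2\ell_j]$, so that $V_0=W_0$. From $V_j$ at time $T-S_j$ we make two steps. One, of duration $s_j$, leads to $V_{j+1}$ at time $T-S_{j+1}$. The other, of duration $S_j$, leads to $V_j$ at time $T$. We do the same with the windows $N-V_j$. At time $T$ these windows cover $[0,N]$, except for $O(\sqrt N)$ sites at each end, where we use that $h$ has slope at most one.

Since $\lambda_j\sqrt{\ell_j}\le2^{-j/4}\lambda\sqrt N$, the total increase is at most $C(t_1)\lambda^2\sqrt N$. The total probability of failure is at most $C(t_1)/\lambda$. This proves \eqref{eq:E2}.

For \eqref{eq:E1}, by (M1) we may start from the flat profile. Stop the process the first time its minimum falls below $-K\sqrt N$. If this happens before $t_1T_N$, the strong Markov property and \eqref{eq:E2} show that, with conditional probability at least $\frac12$,
\[
\max_xh((t_1+1)T_N,x)\le-(K-K')\sqrt N,
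\]
where $K'$ depends only on $t_1$. By Theorem \ref{theo:conv}, this has probability less than $\eps/2$ when $K$ and then $N$ are large.
\end{proof}

\subsection{A gap in the set of discrepancies}
For $\theta>0$ write $I_\theta=[\frac12-\theta,\frac12+\theta]$.

\begin{lemma}\label{lem:gap}
Let $K,t>0$. There exist $\tau\le t$ and $\theta\in(0,\frac1{50})$ such that the following holds for $N$ large. Two processes whose initial heights are bounded by $K\sqrt N$ in absolute value agree on $NI_{4\theta}$ at time $\tau T_N$, with probability at least $\frac34$.
\end{lemma}

\begin{proof}
Let $d=N/10$, and let $T,\kappa$ be as in \eqref{eq:kappa}. We say that an event is \emph{likely} if its probability tends to one as $N\to\infty$ and then $\tau\to0$, uniformly in the initial data. Let $\eta$ be either of the two processes.

\emph{Step 1: removing the reservoirs.} It is likely that $\eta_T=\eta_T^{[2d,N-2d]}$ on $(4d,N-4d]$. To see this we repeat the argument of Section \ref{ssec:end}, with $a=2d$, $b=3d$ and $c=4d$. Since we only need the conclusion at time $T$, the last bound in \eqref{eq:four} is only needed at that time. The two upper bounds follow from \eqref{eq:U}, and the bound on $h(\cdot,a)$ from \eqref{eq:E1}.

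The rescaled initial profile of $h^\circ$ is below $2K-\tau^{-1}(u-\frac3{10})^+$. By (M1), Theorem \ref{theo:conv} and \eqref{eq:mod}, its value at $(\tau,\frac4{10})$ is asymptotically at most
\[
2K+\cc\,\tau^{1/4}-\frac1{100\tau}.
\]
So $h^\circ(T,c)\ge\sqrt N/(200\tau)$ is likely, and Lemma \ref{lem:priority}(a) applies as before.

\emph{Step 2: passing to the line.} Put $m=4N/T$. Let $\xi^m\le\xi^0\le\xi^{-m}$ be jointly stationary on $\bb Z$, with the multi-type invariant law described in \cite{Mar}. Let $\tilde\eta$ be the ASEP on $\bb Z$ which starts from $\eta_0$ on $\Lambda_N$ and from $\xi^0_0$ elsewhere. It is likely that $|\tilde h-h^0|\le\kappa/2$ everywhere at time zero, and hence at all times. The processes $\eta$ and $\tilde\eta$ have the same confined version. By Theorem \ref{theo:conf} and Step 1, it is likely that $\eta_T=\tilde\eta_T$ on $(4d,N-4d]$.

\emph{Step 3: ordering.} Let $w=\tilde h-h^m$. Call a site $x$ \emph{bad} if $\xi^m(x)=1$ and $\tilde\eta(x)=0$, and call $w(x)$ its level. Bad sites are never created. They move to neighbouring sites without changing their level, or they disappear. At time zero all of them lie in $\Lambda_N$, where $h^0\le h^m$. So it is likely that all their levels are at most $\kappa$. On the other hand, by Proposition \ref{prop:max}, it is likely that for all $0\le x\le N$
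\[
w(T,x)\ge\tfrac12m^2T-mN-2\kappa=\frac{4N^2}T-2\kappa>\kappa .
\]
Then there is no bad site in $\Lambda_N$ at time $T$. Together with the symmetric statement, this shows that it is likely that
\[
\xi^m_T\le\tilde\eta_T\le\xi^{-m}_T\qquad\text{on }\Lambda_N.
\]
We now fix $\tau$ so that, with probability at least $\frac78$, both processes lie between $\xi^m_T$ and $\xi^{-m}_T$ on $(4d,N-4d]$.

\emph{Step 4: the stationary pair.} By \cite{Mar}, the sites where $\xi^m\ne\xi^{-m}$ are distributed as the unused services of the following stationary queue, indexed by the sites. Arrivals and services are independent Bernoulli sequences, of parameters $\frac{1-m}2$ and $\frac{1+m}2$. A service that coincides with an arrival is used and leaves the queue length $Q$ unchanged. Any other service is unused with probability $r^Q$, and otherwise removes one customer.

Thus $Q$ is a birth and death chain. Its stationary weights are proportional to
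\[
\Big(\frac{1-m}{1+m}\Big)^{2n}\prod_{i=1}^n(1-r^i)^{-1},\qquad n\ge0,
\]
so $\bb P(Q=n)\le Cm\le C/(\tau\sqrt N)$ for every $n$. Let $A=\theta^{1/4}\sqrt N$. When the queue enters $NI_{4\theta}$, its length exceeds $2A$ except with probability $C\theta^{1/4}/\tau$. Along this interval it decreases by at most the number of services minus the number of arrivals. For $\theta$ small, Kolmogorov's inequality shows that this random walk stays below $A$ except with probability $C\theta^{1/2}$. As long as $Q\ge A$, the probability of seeing an unused service is at most $Nr^A$. So for $\theta$ small and $N$ large, $\xi^m_T=\xi^{-m}_T$ on $NI_{4\theta}$ with probability at least $\frac78$.
\end{proof}

\subsection{A large fluctuation inside the gap}
For a Lipschitz function $f$, let $h_f$ be a process whose initial height is within distance $2$ of $-(N/2)^{1/2}f(\cdot/N)$. In particular $h_0$ starts from the flat profile.

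\begin{lemma}\label{lem:dip}
Let $K,t>0$ and $\theta\in(0,\frac1{50})$. There exist a Lipschitz function $f\le0$ supported in $I_{4\theta}$, and a time $t'\le2t$, such that
\[
\liminf_{N\to\infty}\bb P\Big(\min_xh_f(t'T_N,x)-\max_xh_0(t'T_N,x)\ge10K\sqrt N\Big)>0 .
\]
\end{lemma}

\begin{proof}
Let $\Theta>0$. We first find $\tau\le t$ and $f$ such that
\begin{equation}\label{eq:dip}
\bb P\Big(\max_u\hh^0(\tau,u)>\max_u\hh^f(\tau,u)+\Theta\Big)>0 .
\end{equation}
Let $\cc$ be the constant in \eqref{eq:mod} for the region $[0,1]\times[0,1]$. Set $I^-=[0,\frac12-2\theta]$ and $I^+=[\frac12+2\theta,1]$, and define
\begin{gather*}
E_0=\Big\{\cc\le\tfrac1{10}\theta^2\tau^{-5/4}\Big\},\qquad E_1=\Big\{\hh^0_{I_\theta}(\tau,\tfrac12)\ge\Theta+2\Big\},\\
E_2=\Big\{\hh^0_{I^-}(\tau,\cdot)\le1,\ \ \hh^0_{I^+}(\tau,\cdot)\le1\Big\}.
\end{gather*}
On $E_0$, by \eqref{eq:wander}, a path on $[0,\tau]$ which visits two points of $[0,1]$ at distance $\theta$ has negative length. So on $E_0$ a geodesic from $(\frac12,0)$ to $(\frac12,\tau)$ of positive length stays in $I_\theta$. For $\tau$ small, the Tracy--Widom tail and \eqref{eq:mod} give
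\[
\bb P(E_1)\ge e^{-C\tau^{-1/2}}-\bb P(E_0^c),\qquad\bb P(E_0^c)\le Ce^{-\tau^{-15/8}/C},\qquad\bb P(E_2)\ge\tfrac12,
\]
where $C$ depends on $\theta$ and $\Theta$. The events $E_1$ and $E_2$ are independent by Remark \ref{rem:indep}. Hence $E_0\cap E_1\cap E_2$ has positive probability for $\tau$ small enough.

Choose $f$ equal to $-\theta^2/\tau$ on $I_{3\theta}$. On $E_0\cap E_2$ we have $\hh^f(\tau,\cdot)\le1$. Indeed, a path that starts in $I_{3\theta}$ contributes a negative value by \eqref{eq:mod}. A path that starts outside $I_{3\theta}$ and enters $I_{2\theta}$ has negative length. Any other path stays in $I^-$ or $I^+$. On $E_1$ we have $\hh^0(\tau,\frac12)\ge\Theta+2$, and \eqref{eq:dip} follows.

By Theorem \ref{theo:conv}, with probability bounded away from zero,
\[
\min_xh_0(\tau T_N,x)\le\min_xh_f(\tau T_N,x)-\Theta\sqrt{N/2}.
\]
We run both processes for a further time $tT_N$, and apply \eqref{eq:E2} to $h_0$ and \eqref{eq:E1} to $h_f$, with $\eps=\frac14$. The constant of Proposition \ref{prop:spread} does not depend on $\Theta$, so it is enough to choose $\Theta$ large.
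\end{proof}

\subsection{End of the proof of Theorem \ref{theo:mix}}
Let $\eta^-$ and $\eta^+$ start from the empty and the full configuration. By (M1) every other copy lies between them, so $d_N(T)\le\bb P(\eta^-_T\ne\eta^+_T)$. Once they agree, they agree forever. We show that for every $t>0$,
\begin{equation}\label{eq:coal}
\liminf_{N\to\infty}\bb P\big(\eta^-_{4tT_N}=\eta^+_{4tT_N}\big)>0 .
\end{equation}

We apply Proposition \ref{prop:spread} up to time $tT_N$, then Lemma \ref{lem:gap}, and Proposition \ref{prop:spread} once more. This provides $K,\theta$ and a deterministic time $T_1\le2tT_N$ such that, with probability at least $\frac12$, at time $T_1$ both heights have oscillation at most $K\sqrt N$ and $\eta^-=\eta^+$ on $[a,b]=NI_{4\theta}$. We condition on such a state and restart the time from zero. We normalize both heights to be bounded by $K\sqrt N$. There are at most $K\sqrt N$ discrepancies.

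Let $f,t'$ be given by Lemma \ref{lem:dip}, let $T=t'T_N$, and let $\mc E$ be the event in that lemma. Let $\eta^{\rm mid}$ start from $\eta^+$ on the sites $x\le b$ and from $\eta^-$ on the others. We apply Lemma \ref{lem:priority}(b) to
\[
\eta^1=\eta^{\rm mid},\qquad\eta^2=\eta^+,
\]
and to the process $\eta^3$ obtained from $\eta^+$ by filling at time zero all sites $x\le b$. Here $R\le K\sqrt N$, and we take $M=K\sqrt N$.

At time zero $h^3=h^2$ to the right of $b$, and $h^3(0,x)=h^2(0,b)+b-x$ to the left of $b$. Since $f$ is Lipschitz and vanishes to the right of $b/N$, for $N$ large we have
\[
h^3\ge h_f-K\sqrt N-2,\qquad h^2\le h_0+K\sqrt N+2 .
\]
By (M1) these inequalities persist. On $\mc E$ we therefore have
\[
k(T,N)\ge\tfrac12(h^3-h^2)(T,N)\ge4K\sqrt N-2\ge R+M .
\]
So $\eta^{\rm mid}_T=\eta^+_T$ on $\mc E$, outside an event of vanishing probability.

The discrepancies between $\eta^-$ and $\eta^{\rm mid}$ are initially to the left of $a$. We use the symmetric argument, in which the sites of $\eta^-$ to the right of $a$ are emptied. On the same event $\mc E$ it gives $\eta^-_T=\eta_T^{\rm mid}$, again outside an event of vanishing probability. This proves \eqref{eq:coal}, and hence item (2).

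By the Markov property and (M1), the function $T\mapsto\bb P(\eta^-_T\ne\eta_T^+)$ is submultiplicative. So \eqref{eq:coal} gives
\begin{equation}\label{eq:exp}
\bb P\big(\eta^-_{tT_N}\ne\eta^+_{tT_N}\big)\le Ce^{-t/C}
\end{equation}
for $N$ large. For each of the remaining values of $N$, coalescence in unit time has positive probability, so \eqref{eq:exp} holds for all $N$. This proves item (3).

For item (1), start from the profile $f(u)=Pu$. For $u\in(0,1)$ we have $\hh^f(t,u)\to f(u)$ as $t\to0$. The upper bound follows from \eqref{eq:mod}. For the lower bound, note that by \eqref{eq:mod} and \eqref{eq:wander} the geodesic from $(u,0)$ to $(u,t)$ stays in $[0,1]$ when $t$ is small. By Theorem \ref{theo:conv}, the event
\[
\hh^N(t,\tfrac23)-\hh^N(t,\tfrac13)>P/6
\]
has probability close to one for $t$ small and $N$ large. This event depends only on $\eta_{tT_N}$. By Proposition \ref{prop:stat}, its probability under $\mu_N$ is small when $P$ is large. This proves item (1).

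Items (1) and (3) give the order of the mixing time. By item (2), the quantity $\limsup_Nt^N_{\rm mix}(1-\eps)/T_N$ tends to zero with $\eps$, whereas $\liminf_Nt^N_{\rm mix}(\frac12)/T_N>0$. This excludes cutoff. \qed

\begin{proof}[Proof of Corollary \ref{cor:erg}]
By the contraction property, Theorem \ref{theo:conv} extends to random initial profiles that converge in law. Starting from $\mu_N$ and using Proposition \ref{prop:stat}, we get the invariance. Now couple this stationary process with one started from $f_N\to f$. By \eqref{eq:exp}, their heights at time $tT_N$ differ by a constant with probability at least $1-Ce^{-t/C}$. This event is closed in $C([0,1])^2$, so the same bound holds in the limit.
\end{proof}

\appendix
\section{Estimates on the invariant measures}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:stat}]
In the maximal current phase, the matrix product solution of \cite{USW} gives $\mc J_N=Z_{N-1}/Z_N$, with
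\[
Z_N=\int_0^\pi(2+2\cos\varphi)^N\,\bigg|\frac{(e^{2i\varphi};r)_\infty}{\prod_{k=1}^4(a_ke^{i\varphi};r)_\infty}\bigg|^2\,d\varphi .
\]
Here $(z;r)_\infty=\prod_{n\ge0}(1-zr^n)$, and the parameters $a_k\in(-1,1)$ depend on the rates. The weight is bounded, and is equivalent to a positive multiple of $\varphi^2$ at zero. The quantity $4\mc J_N-1$ is the mean of $\tan^2(\varphi/2)$ under the normalized integrand of $Z_N$. By Laplace's method, $\sqrt N\varphi$ has a limiting density proportional to $z^2e^{-z^2/4}$, whose second moment is $6$. Hence $4\mc J_N-1\sim\frac3{2N}$.

Bryc and Wang \cite{BW} proved that the finite-dimensional distributions of the profile converge to those of $B+B^{\rm ex}$. They also proved convergence to a continuous process when exactly one of the inequalities in \eqref{eq:MC} is an equality. It remains to check tightness.

Let $\mu_N^+$ be the invariant measure when $\beta$ is lowered to $\delta+\frac12$, and $\mu_N^-$ the one when $\alpha$ is lowered to $\gamma+\frac12$. When both are lowered, the invariant measure is the Bernoulli product measure $\nu$ of density $\frac12$. By monotonicity in the rates, both $\nu$ and $\mu_N$ lie stochastically between $\mu_N^-$ and $\mu_N^+$.

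Under a monotone coupling of $\nu$ and $\mu_N^+$, the two heights differ by a monotone function. The oscillation of the second height on an interval is thus bounded by twice the oscillation of the first, plus the absolute value of its own increment over that interval. On a fixed grid these increments converge to those of a continuous process. So the profile is tight under $\mu_N^+$, and likewise under $\mu_N^-$. Its increments under $\mu_N$ lie between those under $\mu^\pm_N$, which gives tightness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:max}]
The mean of $h^m(t,x)$ is $mx-\frac12m^2t$. Let $Y(t,y)$ be the centered height at $(t,\lfloor mt\rfloor+y)$. Landon and Sosoe \cite{LS} proved that
\[
\bb P\big(|Y(t,0)|>zt^{1/3}\big)\le Ce^{-z^{3/2}/C},\qquad 1\le z\le t^{2/3}/C,
\]
uniformly for densities in a compact subset of $(0,1)$. Larger deviations are controlled by the number of clock rings. Using stationarity and the product structure at fixed time, we obtain for every $n\ge2$
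\[
\|Y(t,y)-Y(t',y')\|_{L^n}\le C_n\big(1+|t-t'|^{1/3}+|y-y'|^{1/2}\big).
\]
For $n$ large, Kolmogorov's chaining argument bounds the $L^n$ norm of the maximum over integer times $t\le\ell^{3/2}$ and $|y|\le11\ell$ by $C_n\sqrt\ell$. The oscillation over a unit time interval is bounded in terms of the number of rings of a few clocks. Its maximum over the $O(\ell^{5/2})$ cells has $L^n$ norm at most $C_n\ell^{5/(2n)}$, which is smaller.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACH1} A. Aggarwal, I. Corwin and M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.

\bibitem{ACH2} A. Aggarwal, I. Corwin and M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.

\bibitem{ACS} A. Aggarwal, I. Corwin and D. Schmid. Periodic directed landscape. arXiv:2607.18104.

\bibitem{BLL} J. Baik, Y. Liao and Z. Liu. Periodic KPZ fixed point with general initial conditions. arXiv:2603.01964.

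\bibitem{BBS} M. Bal\'azs, O. Busani and T. Sepp\"al\"ainen. Local stationarity in exponential last-passage percolation. \emph{Probab. Theory Related Fields} 180 (2021).

\bibitem{BS} M. Bal\'azs and T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010).

\bibitem{BW} W. Bryc and Y. Wang. Limit fluctuations for density of asymmetric simple exclusion processes with open boundaries. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).

\bibitem{CS} I. Corwin and H. Shen. Open ASEP in the weakly asymmetric regime. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem{DZ} D. Dauvergne and L. Zhang. The directed landscape in half-space. arXiv:2604.10020.

\bibitem{dGE} J. de Gier and F. H. L. Essler. Exact spectral gaps of the asymmetric exclusion process with open boundaries. \emph{J. Stat. Mech.} (2006), P12011.

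\bibitem{DEL} B. Derrida, C. Enaud and J. L. Lebowitz. The asymmetric exclusion process and Brownian excursions. \emph{J. Stat. Phys.} 115 (2004).

\bibitem{FS} P. L. Ferrari and D. Schmid. Mixing times for the open ASEP at the triple point. Preprint (2025).

\bibitem{GNS} N. Gantert, E. Nestoridi and D. Schmid. Mixing times for the simple exclusion process with open boundaries. \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem{GPS} P. Gon\c calves, N. Perkowski and M. Simon. Derivation of the stochastic Burgers equation with Dirichlet boundary conditions from the WASEP. \emph{Ann. H. Lebesgue} 3 (2020).

\bibitem{LS} B. Landon and P. Sosoe. Tail estimates for the stationary stochastic six-vertex model and ASEP. \emph{Probab. Math. Phys.} 6 (2025).

\bibitem{Mar} J. B. Martin. Stationary distributions of the multi-type ASEP. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).

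\bibitem{Par} S. Parekh. The KPZ limit of ASEP with boundary. \emph{Comm. Math. Phys.} 365 (2019).

\bibitem{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem{Sch} D. Schmid. Mixing times for the TASEP in the maximal current phase. \emph{Ann. Probab.} 51 (2023).

\bibitem{SS} D. Schmid and A. Sly. Mixing times for the TASEP on the circle. arXiv:2203.11896.

\bibitem{USW} M. Uchiyama, T. Sasamoto and M. Wadati. Asymmetric simple exclusion process with open boundaries and Askey--Wilson polynomials. \emph{J. Phys. A} 37 (2004).

\bibitem{Yang} K. Yang. KPZ equation from open ASEP with general boundary asymmetry. arXiv:2507.11537.

\bibitem{Zha} X. Zhang. TASEP in half-space. Preprint (2024).

\end{thebibliography}

\end{document}
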